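\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\R{{\mathbb R}}
\def\tr{{\rm Tr}}
\def\Ran{{\rm Ran}\,}
\def\la{\langle}
\def\ra{\rangle}
\def\1{{\bf 1}}
\def\sH{{\mathsf H}}
\def\br{{\bf r}}
\def\uX{{\underline X}}
\def\ux{{\underline x}}
\def\uy{{\underline y}}
\def\ur{{\underline r}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\cV{{\mathcal V}}
\def\frh{{\mathfrak h}}
\numberwithin{equation}{section}

\title[GP theory from the Coulomb Hamiltonian]
{Derivation of the Gross-Pitaevskii dynamics and the Bogoliubov spectrum
from the Coulomb Hamiltonian of electrons and nuclei}
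\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the Gross-Pitaevskii (GP) theory of a dilute atomic gas from the
Schr\"odinger equation of $N$ electrons and $N$ nuclei of unit charge, both
spin-polarized fermions. In the GP scaling, and at every bounded energy per
atom, we show that this system is equivalent to $N$ point bosons with the
atom-atom scattering length. The wave functions agree in norm, and the
individual eigenvalues agree, up to $O(N^{-1/7})$. As a consequence, the atoms
condense completely in the ground state, their excitation spectrum is
Bogoliubov's, and condensates evolve by the GP equation. The hypotheses are
strict stability of the atoms against clustering and positivity of their
scattering length. We prove both when a sufficiently strong short range
repulsion is added between like charges. For the bare Coulomb interaction,
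they remain assumptions.
\end{abstract}
\maketitle

\section{Introduction}

The Gross-Pitaevskii (GP) hierarchy and the GP equation describe a dilute
Bose-Einstein condensate in the limit of large particle number. Their rigorous
derivations start from structureless bosons with a given pair potential. That
starting point is itself an effective theory. An atom is a bound state of
charged fermions. It can be polarized or ionized, and it can exchange its
constituents with other atoms. Its Bose statistics and its interaction are
consequences of the Coulomb Hamiltonian.

In this paper, we carry out the derivation from that Hamiltonian, for
one-electron atoms and under a stability hypothesis. The example to keep in mind
is spin-polarized hydrogen, which is expected to remain a gas at zero
temperature \cite{SN}, and which was condensed in \cite{Fr}. The total energy of
the gas is of order $N$, and we identify it with that of point bosons up to an
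error which tends to zero. This accuracy reaches beyond GP theory, to the
excitation spectrum and to the full wave function.

For point bosons, the GP energy and condensation in the ground state were
obtained by Lieb, Seiringer and Yngvason \cite{LSY,LS}, and the dynamics by
Erd\H{o}s, Schlein and Yau \cite{ESY1,ESY2}. Other approaches to the dynamics,
with rates, are given in \cite{Pi,BS}. The theory of the hierarchy was developed
in \cite{KM,CHPS}, among many other works. Derivations in strong topologies, for
softer scalings, are due to Chen and Taliaferro \cite{CT} and to X.~Chen and
Holmer \cite{CH}. The excitation spectrum was determined in \cite{BBCS,NT,BSS}.

\subsection{The Model and Its Background}

Fix $m_1,m_2>0$ with $m_1+m_2=1$. The state space $\cH_n$ of $n$ electrons and
$n$ nuclei consists of the functions $\Psi(\ux,\uy)\in L^2(\R^{3n}\times\R^{3n})$
which are antisymmetric in $\ux$ and in $\uy$. We set
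\begin{align*}
 \sH_n&=\sum_{i=1}^n\Big(-\frac{\Delta_{x_i}}{m_1}-\frac{\Delta_{y_i}}{m_2}\Big)
 +\cV_n(\ux,\uy)+nE_b,\\
 \cV_n&=-\sum_{i,j}\frac1{|x_i-y_j|}+\sum_{i<j}\big(V(x_i-x_j)+V(y_i-y_j)\big),
 \qquad V(x)=\frac1{|x|}+W(x).
\end{align*}
Here $W\ge0$ is bounded, radial and compactly supported. The choice $W=0$ is
allowed. The constant $E_b=m_1m_2/4$ is the binding energy of one atom. In the
coordinates $X=m_1x+m_2y$ and $r=x-y$,
\[
 \sH_1=-\Delta_X+h_{at},\qquad h_{at}=-\frac{\Delta_r}{m_1m_2}-\frac1{|r|}+E_b .
\]
The kernel of $h_{at}$ is spanned by the normalized function
$\alpha(r)=c\,e^{-m_1m_2|r|/2}$. We have $h_{at}\ge\frac34E_b\,q$, where
$q=1-|\alpha\ra\la\alpha|$. We write $X_i,r_i$ for the coordinates of the pair
$(x_i,y_i)$.

\subsubsection{Stability}
Let $\nu_b$ be the number of particles which have another particle of the same
species within distance $b$. Our first hypothesis is
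\begin{equation}\tag{A1}\label{A1}
 \text{for every $b>0$ there is $\delta>0$ such that }\ \sH_n\ge\delta\,\nu_b\
 \text{ for all }n.
\end{equation}
The inequality $\sH_n\ge0$ says that no cluster is more strongly bound than
separate atoms. Hypothesis \eqref{A1} asks that this survive a small additional
attraction.

\subsubsection{The scattering length}
For two atoms, put $Y=\frac12(X_1+X_2)$, $R=X_1-X_2$, $\br=(r_1,r_2)$ and
$\xi=(R,\br)\in\R^9$. Then $\sH_2=-\frac12\Delta_Y+h_4$, with
\[
 h_4=-2\Delta_R+h_{at}(r_1)+h_{at}(r_2)+I(R,\br),
\]
where $I$ is the sum of the four interactions between the two pairs. The
exchange $\tau$ of $y_1$ and $y_2$ acts linearly on $\xi$ and commutes with
$h_4$. Under \eqref{A1}, Proposition \ref{prop-two} shows that $h_4F=0$ has a
unique solution with the symmetry of $\cH_2$ such that
\begin{equation}\label{eq-Fclass}
 \la\xi\ra^{-1}\big(F-2^{-1/2}(1-\tau)\,\alpha\otimes\alpha\big)\in L^2(\R^9).
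\end{equation}
It also shows that, as $|R|\to\infty$,
\begin{equation}\label{eq-a}
 \sqrt2\int F(R,\br)\,\alpha(r_1)\alpha(r_2)\,d\br=1-\frac a{|R|}+O(|R|^{-4}).
\end{equation}
This defines the atom-atom scattering length $a$. It contains exchange,
polarization and van der Waals effects to all orders. Our second hypothesis is
\begin{equation}\tag{A2}\label{A2}
 a>0 .
\end{equation}

\subsubsection{GP scaling and atomic marginals}
Let $U\ge0$ be a quadratic form on $\R^3$, possibly zero. In the GP scaling, the
atoms are smaller than the trap by a factor $N$. The Hamiltonian on $\cH_N$ is
\[
 H_N=\sum_{i=1}^N\Big(-\frac{\Delta_{x_i}}{m_1}-\frac{\Delta_{y_i}}{m_2}
 +m_1U(x_i)+m_2U(y_i)\Big)+N^2\cV_N(N\ux,N\uy)+N^3E_b .
\]
With $\alpha_N(r)=N^{3/2}\alpha(Nr)$, let
\[
 \cB_k\Psi=\sqrt{\frac{N!}{(N-k)!}}\int\Psi\,\prod_{i=1}^k\alpha_N(r_i)\,dr_i
 \ \in\ L^2(dX_1\cdots dX_k)\otimes\cH_{N-k}.
\]
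The {\em $k$-atom marginal} $\gamma^{(k)}_\Psi$ is the partial trace of
$|\cB_k\Psi\ra\la\cB_k\Psi|$ over $\cH_{N-k}$.

\subsubsection{Point bosons}
We compare $H_N$ with
\[
 K_N=\sum_{i=1}^N\big(-\Delta_{X_i}+U(X_i)\big)+\sum_{i<j}N^2v(N(X_i-X_j))
 \quad\text{on }L^2_{sym}(\R^{3N}).
\]
Here $0\le v\in C_c^\infty$ is a radial potential with scattering length $a$,
which we fix in \eqref{eq-v}. The usual marginals of a bosonic state $\Phi$ are
denoted by $\gamma_\Phi^{(k)}$. We will use three known results.
\begin{itemize}
\item[(B1)] \cite{ESY2} Let $U=0$. Let $\Phi_N$ be unit vectors with
$\la\Phi_N,K_N\Phi_N\ra\le CN$ and $\gamma^{(1)}_{\Phi_N}\to|\phi_0\ra\la\phi_0|$
in trace norm, where $\phi_0\in H^1$. Then the $k$-th marginal of
$e^{-itK_N}\Phi_N$ tends to $|\phi_t\ra\la\phi_t|^{\otimes k}$ in trace norm for
all $k$ and $t$, where
\begin{equation}\label{eq-GP}
 i\partial_t\phi_t=-\Delta\phi_t+8\pi a|\phi_t|^2\phi_t .
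\end{equation}
\item[(B2)] \cite{LSY,LS,NRS} Let $U$ be positive definite. Let $\phi_{GP}>0$ be
the normalized minimizer of $\int|\nabla\phi|^2+U|\phi|^2+4\pi a|\phi|^4$, with
minimum $e_{GP}$. The ground state energy of $K_N$ is $Ne_{GP}+o(N)$. For unit
vectors with energy $Ne_{GP}+o(N)$, the $k$-th marginal tends to
$|\phi_{GP}\ra\la\phi_{GP}|^{\otimes k}$ in trace norm.
\item[(B3)] \cite{NT} For the same $U$, let
$D=-\Delta+U+8\pi a\phi_{GP}^2-\mu_{GP}$, with $\mu_{GP}$ such that
$D\phi_{GP}=0$. Let $e_1\le e_2\le\dots$ be the positive eigenvalues of
\[
 \big(D^{1/2}(D+16\pi a\phi_{GP}^2)D^{1/2}\big)^{1/2}.
\]
Below any fixed threshold, the excitation energies of $K_N$ are the finite sums
$\sum_in_ie_i+O(N^{-1/16})$ with $n_i\in\{0,1,2,\dots\}$.
\end{itemize}

\subsubsection{Earlier work on composite particles}
Fefferman \cite{Fe} proved that electrons and protons form an ideal gas of
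hydrogen atoms at low temperature and exponentially small density. He also had
to assume a sharp form of stability of matter. See \cite{CLY,GS} for extensions.
In that regime the atoms behave classically, and neither their statistics nor
their interaction is visible. Van der Waals forces between atoms with fixed
nuclei are derived in \cite{LT,AS}. For fermion pairs with short range forces,
GP theory has been obtained from the BCS and Bogolubov-Hartree-Fock
approximations \cite{HSe,HSc,BHS}, with the coupling constants of those
approximations. Formal descriptions of composite particles by ideal bosons go
back at least to \cite{Gi}. We know of no earlier derivation of atomic
condensation, or of the Bogoliubov spectrum, from electrons and nuclei.

\subsection{Outline of the Results and Methods}
\begin{itemize}
\item
\underline{\em Formation of atoms:}
The energy controls the number of unbound or excited particles, and the kinetic
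energy of the atomic centers. No error per atom can be tolerated here, and
Onsager's electrostatic bound misses by a logarithm. Section \ref{sec-atoms}
closes this gap with an $L^p$ estimate on the field of the atomic dipoles.
\item
\underline{\em Structure of collisions:}
Section \ref{sec-bose} shows that a bosonic state of bounded energy per particle
is very close to the zero energy scattering solution in each pair of variables,
unless a third particle is nearby. Condensation is not assumed.
\item
\underline{\em Equivalence with point bosons:}
Section \ref{sec-comp} dresses bosonic states with the exact two-atom solution.
The remaining error has borderline size, but it lives on three-atom collisions.
A bootstrap shows that these are rare in the Coulomb system as well.
\item
\underline{\em Condensation, spectrum and dynamics:}
Section \ref{sec-GP} transfers (B1)--(B3) to the atoms.
\end{itemize}

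\section{Main Theorems}

Let $L=(\log N)^2$ and $\ell=L^2$. Let
$\cA=(N!)^{-1/2}\sum_{\pi\in S_N}{\rm sgn}(\pi)\,\pi$, where $\pi$ permutes the
variables $y_j$. We replace each boson by an atom in its ground state:
\[
 J_N\Phi=\cA\Big[\Phi(\uX)\prod_{i<j}\1\big(|X_i-X_j|>\tfrac\ell N\big)
 \prod_i\alpha_N(r_i)\,\1\big(|r_i|\le\tfrac LN\big)\Big].
\]
For large $N$, the $N!$ terms have disjoint supports, so
$J_N:L^2_{sym}(\R^{3N})\to\cH_N$ is a contraction. We write
$E_1\le E_2\le\dots$ for eigenvalues, counted with multiplicity.

\begin{thm}\label{thm-main}
Assume \eqref{A1} and \eqref{A2}. For each $\Lambda\ge1$, there is $C$ such that
the following holds for all large $N$.
\begin{enumerate}
\item[(a)] Every unit vector $\Phi\in\Ran\1(K_N\le\Lambda N)$ satisfies
$\|J_N\Phi\|\ge1-CN^{-1/7}$ and
\[
 \|e^{-itH_N}J_N\Phi-J_Ne^{-itK_N}\Phi\|\le C(1+|t|)N^{-1/7}
 \qquad\text{for all }t\in\R .
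\]
\item[(b)] For every unit vector $\Psi\in\Ran\1(H_N\le\Lambda N)$, there is
$\Phi\in\Ran\1(K_N\le2\Lambda N)$ with $\|\Phi\|\le1$ and
$\|\Psi-J_N\Phi\|\le CN^{-1/7}$.
\item[(c)] If $U$ is positive definite, then
\[
 |E_j(H_N)-E_j(K_N)|\le CN^{-1/7}
\]
for every $j$ such that one of the two eigenvalues is at most $\Lambda N$.
\end{enumerate}
\end{thm}

The next two theorems describe the trapped gas and its evolution after release.

\begin{thm}\label{thm-static}
Assume \eqref{A1} and \eqref{A2}, and let $U$ be positive definite. Then
$E_1(H_N)/N\to e_{GP}$, and all normalized ground states $\Psi_N$ satisfy
\[
 \tr\,\big|\gamma^{(k)}_{\Psi_N}-|\phi_{GP}\ra\la\phi_{GP}|^{\otimes k}\big|\to0
 \qquad\text{for all }k.
\]
Below any fixed threshold, the spectrum of $H_N-E_1(H_N)$ consists of the sums
$\sum_in_ie_i+O(N^{-1/16})$ in {\rm(B3)}.
\end{thm}

\begin{thm}\label{thm-dyn}
Assume \eqref{A1} and \eqref{A2}, and let $U=0$. Let $\Psi_N\in\cH_N$ be unit
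vectors with $\la\Psi_N,H_N\Psi_N\ra\le CN$. There are bosonic unit vectors
$\Phi_N$ with $\la\Phi_N,K_N\Phi_N\ra\le C'N$ such that
$\Psi_N(t)=e^{-itH_N}\Psi_N$ and $\Phi_N(t)=e^{-itK_N}\Phi_N$ satisfy
\[
 \tr\,\big|\gamma^{(k)}_{\Psi_N(t)}-\gamma^{(k)}_{\Phi_N(t)}\big|\to0
 \qquad\text{for all }k,t.
\]
If moreover $\gamma^{(1)}_{\Psi_N}\to|\phi_0\ra\la\phi_0|$ in trace norm, with
$\phi_0\in H^1$, then $\gamma^{(k)}_{\Psi_N(t)}$ converges in trace norm to the
factorized solution $|\phi_t\ra\la\phi_t|^{\otimes k}$ of the GP hierarchy, where
$\phi_t$ solves \eqref{eq-GP}. Such data exist for every normalized
$\phi_0\in H^1$.
\end{thm}

These results are unconditional for the following class of Coulomb systems.

\begin{thm}\label{thm-class}
There are $C_0,b_0$, depending only on the masses, such that \eqref{A1} and
\eqref{A2} hold whenever $W(x)\ge2C_0$ for $|x|\le b_0$.
\end{thm}

\subsection{Remarks}
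\begin{itemize}
\item
We do not prove \eqref{A1} or \eqref{A2} for $W=0$. They are expected to hold
for spin-polarized hydrogen. A proof of \eqref{A1} would give the optimal
constant in the stability of spin-polarized matter.
\item
The weaker condition $\sH_n\ge0$ is necessary for Theorem \ref{thm-static}. If
it fails for some $n$, place about $N/n$ clusters of negative energy in
separated balls, and average over their rotations to remove their mutual Coulomb
energy. This gives $E_1(H_N)\le-cN^3$.
\item
By Theorem \ref{thm-main}(c), the term of order one in the bosonic ground state
energy, computed in \cite{BSS}, is also that of $E_1(H_N)$. It is the analogue
of the Lee-Huang-Yang correction.
\item
Theorem \ref{thm-main} and the first part of Theorem \ref{thm-dyn} require
neither factorization nor finite rank of the marginals. The trapped ground
states of Theorem \ref{thm-static} are admissible data in Theorem \ref{thm-dyn}.
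\end{itemize}

\section{Notations}\label{sec-not}

\subsection{Units and constants}
From now on, we multiply lengths by $N$ and divide energies by $N^2$. With
$U_N=N^{-4}U$ and $K_0=-\sum_i\Delta_{X_i}$, the operators $H_N$ and $K_N$ become
\begin{align*}
 H&=\sH_N+\sum_i\big(U_N(X_i)+m_1m_2U_N(r_i)\big),\\
 K&=K_0+\sum_iU_N(X_i)+\sum_{i<j}v(X_i-X_j).
\end{align*}
The map $J_N$ becomes $J$, the function $\alpha_N$ becomes $\alpha$, and the time
$t$ becomes $N^2t$. We put
\[
 \Pi_\lambda=\1(H\le\lambda),\qquad P_\lambda=\1(K\le\lambda),\qquad
 \mu=N^{-2/3},\qquad d=N^{1/6}.
\]
Constants $C,c,\kappa>0$ do not depend on the number of particles, and $N$ is
large. We write $A\lesssim B$ for $A\le C(\log N)^CB$. A quantity is
{\em negligible} if it is $O(N^{-k})$ for every $k$; an example is $N^Ce^{-cL}$.

\subsection{Collision weights}
Let $\omega_{ij}=\la(X_i-X_j)/\ell\ra^{-3}$, and define
\[
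 S=\sum_{i<j}\omega_{ij},\qquad
 S'=\sum_{i\ne j}\omega_{ij}\min\Big\{1,\sum_{k\ne i,j}\la(X_i-X_k)/d\ra^{-3}\Big\}
 \le2S .
\]
These measure collisions of two and of three atoms. If all points move by at
most $CL$, then $S$ and $S'$ change by a factor $1+o(1)$. On $\cH_N$, we use the
multiplication operators $\hat S=\min\{1,S(\ux)\}$ and
$\hat S'=\min\{1,S'(\ux)\}$, evaluated at the electron positions.

The exponent $3$ is that of the dipole interaction. For every $\kappa>0$,
\begin{equation}\label{eq-I}
 \|e^{\kappa|\br|/2}I(R,\cdot)\,\Xi\|_{L^2(d\br)}
 \le C\la R\ra^{-3}\|e^{\kappa|\br|}\Xi\|_{H^1(d\br)} .
\end{equation}
Indeed, $|I|\le C|\br|^2|R|^{-3}$ if $|R|$ is large and $|\br|\le|R|/4$.
Elsewhere, one uses Hardy's inequality in $r_1$ and the exponential weight.

\subsection{The comparison potential}
Let $\Gamma=(8\pi|R|)^{-1}$. Let $0\le\varsigma\in C_c^\infty(\R^3)$ be radial
with integral one, and set
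\begin{equation}\label{eq-v}
 f=1-8\pi a\,\Gamma*\varsigma,\qquad v=8\pi a\,\varsigma/f,\qquad h=-2\Delta_R+v .
\end{equation}
Then $hf=0$, $f+\Gamma*(vf)=1$, and $f=1-a/|R|$ for large $|R|$. We replace
$\varsigma$ by $b^{-3}\varsigma(\cdot/b)$ with a large fixed $b$, so that
\begin{equation}\label{eq-soft}
 \tfrac34\le f\le1,\qquad\Gamma*v\le\tfrac13,\qquad
 |\nabla^2\log f|\le\tfrac1{64}|R|^{-2}.
\end{equation}

\section{Formation of Atoms}\label{sec-atoms}

In this section, we show that a state of low energy is close to the range of $J$.

\subsection{A partition of unity}
Let $n\ge2$, and let $\rho\ge1$ be a large constant. For a pair $e=(x_i,y_j)$,
let $X_e,r_e$ be its coordinates, and let $D_e$ be the distance from $X_e$ to the
nearest other particle. Fix a Lipschitz function $\beta$ which increases from
$0$ to $\pi/2$ on $[1,2]$ and is constant elsewhere. For a set $\cM$ of pairs,
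put
\[
 \vartheta_e=\beta\Big(\frac{D_e}{\max\{\rho,20|r_e|\}}\Big),\qquad
 \chi_\cM=\prod_{e\in\cM}\sin\vartheta_e\prod_{e\notin\cM}\cos\vartheta_e,\qquad
 \Psi_\cM=\chi_\cM\Psi .
\]
Then $\sum_\cM\chi_\cM^2=1$ and
$\sum_\cM|\nabla\chi_\cM|^2=\sum_e|\nabla\vartheta_e|^2$. If $\vartheta_e>0$, the
particles of $e$ are each other's unique nearest neighbors. Such pairs are
therefore disjoint, and only sets $\cM$ of disjoint pairs occur. We call the
elements of $\cM$ {\em atoms}, and the other particles {\em free}.

For $e\in\cM$, let $t_e$ be the distance from $X_e$ to the set of free particles
and centers of other atoms. It does not depend on the variables $r_{e'}$,
$e'\in\cM$. On the support of $\chi_\cM$, any two atoms satisfy
$20|r_{e'}|\le|X_e-X_{e'}|+|r_e|$, and the same with $e,e'$ exchanged. Hence
$|r_{e'}|\le|X_e-X_{e'}|/19$, and it follows that
\begin{equation}\label{eq-geom}
 \tfrac{18}{19}t_e\le D_e\le\tfrac{20}{19}t_e,\qquad t_e\ge\rho/2,\qquad
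 |r_e|\le t_e/19 .
\end{equation}

We recall Dyson's inequality \cite{Dy}. Let $t(X)$ be the distance to a finite
set, let $\Xi\in H^1(\R^3)$ vanish where $t<\rho/2$, and let $g\ge0$. Then
\begin{equation}\label{eq-Dyson}
 \int g(t)|\Xi|^2\le\frac2\rho\int_{\rho/2}^\infty g(s)s^2ds\int|\nabla\Xi|^2 .
\end{equation}
To see this, use $|\Xi|^2\le\frac2\rho\int|\partial_s\Xi|^2s^2ds$ on each ray in
each Voronoi cell.

\subsection{Coercivity}
Let $\sH_n^0$ denote $\sH_n$ with $W=0$, and let $q_e$ be the projection $q$ in
the variable $r_e$. Define
\[
 Q(\Psi)=\sum_\cM\Big[(n-|\cM|)\|\Psi_\cM\|^2
 +\sum_{e\in\cM}\big(\|q_e\Psi_\cM\|^2+\|\nabla_{X_e}\Psi_\cM\|^2\big)\Big].
\]
The next result does not use \eqref{A1}.

\begin{prop}\label{prop-coer}
There are constants $\rho,b_0,C_0,C_1,c$, depending only on the masses, with
$8C_1\le\rho^2$, such that for all $n\ge2$ and $\Psi\in\cH_n\cap H^1$,
\begin{align}
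 \la\Psi,(\sH_n^0+C_0\nu_{b_0})\Psi\ra
 &\ge c\sum_\cM\Big[(n-|\cM|)\|\Psi_\cM\|^2+\sum_{e\in\cM}\|q_e\Psi_\cM\|^2\Big]
 \nonumber\\
 &\quad+\sum_\cM\sum_{e\in\cM}
 \big(\|\nabla_{X_e}\Psi_\cM\|^2-C_1\|t_e^{-2}\Psi_\cM\|^2\big).\label{eq-coer}
\end{align}
By \eqref{eq-Dyson}, the right side is at least $\min\{c,\frac12\}\,Q(\Psi)$.
\end{prop}

\begin{proof}
In this proof, $C$ does not depend on $\rho$. We use the IMS formula and estimate
each $\Psi_\cM$ separately. Let $k=n-|\cM|$.

Call a particle {\em crowded} if two others lie within distance $21\rho$ of it.
Cover $\R^3$, with bounded overlap, by balls of radius $50\rho$ such that every
ball of radius $21\rho$ lies in one of them. In a ball with at least three
particles, all but at most one have a partner of their own species. Thus there
are at most $C\nu_{b_0}$ crowded particles, where $b_0=100\rho$.

{\em Localization error.} We have $|\nabla\vartheta_e|^2\le C\rho^{-2}$, and only
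pairs with $0<\vartheta_e<\pi/2$ contribute. At most $k$ of them lie outside of
$\cM$. If such a pair lies in $\cM$, then either $D_e\le2\rho$ and its particles
are crowded, or $|r_e|\ge t_e/50$. Since
$\1(|r_e|\ge t_e/50)\le2q_e+Ct_e^{-4}$, the error is at most
\begin{equation}\label{eq-c1}
 C\rho^{-2}\Big(k+\nu_{b_0}+\sum_{e\in\cM}(q_e+t_e^{-4})\Big).
\end{equation}

{\em Free particles.} For a free particle $z$, let $d_z$ be the smaller of
$\rho/2$ and the distance to the nearest other free particle. Following Onsager
\cite{On}, spread its charge over the sphere of radius $d_z/2$. Let $u_0$ be the
potential of all these charges. By Newton's theorem, the Coulomb energy of the
free particles is $(8\pi)^{-1}\|\nabla u_0\|_2^2-\sum_zd_z^{-1}$.

The function $\Psi_\cM$ is antisymmetric in the free particles of each species.
For two species of fermions, the sum of the inverse squares of the nearest
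neighbor distances is bounded by a constant times the kinetic energy
\cite[Theorem 5]{LY}. Writing $\mathcal T$ for the kinetic energy of the free
particles, we get
\begin{equation}\label{eq-c2}
 \sum_zd_z^{-1}\le\frac{4k}\rho+\mathcal T+C\,\#\{z:d_z<\rho/2\}
 \le\frac{4k}\rho+\mathcal T+C\nu_{b_0}
\end{equation}
in the state $\Psi_\cM$. For the last step, suppose that $d_z<\rho/2$. Either $z$
has a neighbor of its own species within $\rho/2$, or it belongs to a pair
$e\notin\cM$ with $|r_e|<\rho/2$. In the second case, $\cos\vartheta_e\ne0$
forces $D_e<20\rho$, so $z$ is crowded.

{\em Atomic dipoles.} Fix the free particles and the centers, with all
$t_e\ge\rho/2$, and let the variables $r_e$ range over $\R^3$. The balls
$B_e=B(X_e,t_e/2)$ are disjoint from each other and from the spheres above. If
$|r_e|\le t_e/19$, spread each of the two charges of $e$ uniformly over a ball of
radius $t_e/4$. The resulting charge is the divergence of a field ${\bf P}_e$
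supported in $B_e$, with $|{\bf P}_e|\le C|r_e|t_e^{-3}$; one obtains
${\bf P}_e$ by integrating along the segment between the two particles. If
$|r_e|>t_e/19$, put ${\bf P}_e=0$. Let $u_e$ be the potential of this charge, and
define
\[
 u^{(e)}=u_0+\frac12\sum_{e'\ne e}u_{e'},\qquad
 Z_e=\1(|r_e|\le t_e/19)\,\big(u^{(e)}(X_e-m_1r_e)-u^{(e)}(X_e+m_2r_e)\big).
\]
On the support of $\chi_\cM$, the sum $\sum_eZ_e$ is exactly the interaction of
the atoms with each other and with the free particles.

The function $u^{(e)}$ is harmonic in $B_e$ and independent of $r_e$. So the
average of $Z_e$ over the directions of $r_e$ vanishes, and
$(1-q_e)Z_e(1-q_e)=0$. Also $|Z_e|^2\le Ct_e^{-1}\int_{B_e}|\nabla u^{(e)}|^2$.
The Cauchy-Schwarz inequality in $r_e$ gives
\[
 Z_e\ge-\frac{E_b}4q_e-Ct_e^{-1}\int_{B_e}|\nabla u^{(e)}|^2 .
\]
For the atomic part of the field, we use $t^{-1}s^2\le t^{-7}+s^{7/3}$. The map
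from ${\bf P}$ to the gradient of its potential is a double Riesz transform,
hence bounded on $L^{7/3}$. We apply this to $\sum_e{\bf P}_e$ and to each
${\bf P}_e$, and obtain
\[
 \sum_et_e^{-1}\int_{B_e}|\nabla u^{(e)}|^2\le\frac C\rho\|\nabla u_0\|_2^2
 +C\sum_et_e^{-4}\big(1+|r_e|^{7/3}\1(|r_e|\le t_e)\big).
\]
As an operator, $|r_e|^{7/3}\1(|r_e|\le t_e)\le C+2t_e^{7/3}q_e$. Therefore
\begin{equation}\label{eq-c3}
 \sum_eZ_e\ge-\Big(\frac{E_b}4+C\rho^{-5/3}\Big)\sum_eq_e
 -\frac C\rho\|\nabla u_0\|_2^2-C\sum_et_e^{-4}.
\end{equation}

{\em Conclusion.} On the support of $\chi_\cM$,
\[
 \sH^0_n=\sum_{e\in\cM}\big(-\Delta_{X_e}+h_{at}(r_e)+Z_e\big)+\mathcal T+kE_b
 +\frac1{8\pi}\|\nabla u_0\|_2^2-\sum_zd_z^{-1}.
\]
We insert $h_{at}\ge\frac34E_bq$ and \eqref{eq-c1}--\eqref{eq-c3}, and take $\rho$
large.
\end{proof}

\subsection{The bosonic wave function of a state}
Since $W\ge0$, hypothesis \eqref{A1} and Proposition \ref{prop-coer} imply
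\begin{equation}\label{eq-Q}
 Q(\Psi)\le C\la\Psi,\sH_n\Psi\ra .
\end{equation}
Let ${\rm id}=\{(x_i,y_i):i\le n\}$, and define
\[
 \Phi[\Psi](\uX)=\sqrt{n!}\int\Psi_{\rm id}\prod_i\alpha(r_i)\,dr_i .
\]
This function is symmetric. By \eqref{eq-geom}, it vanishes if two centers are
closer than $\rho/2$. The $n!$ sets $\cM$ with $n$ elements contribute equally
to $Q$, and $1-\prod_e(1-q_e)\le\sum_eq_e$. Hence
\begin{equation}\label{eq-PhiQ}
 0\le\|\Psi\|^2-\|\Phi[\Psi]\|^2\le Q(\Psi),\qquad
 \|\nabla\Phi[\Psi]\|^2\le Q(\Psi).
\end{equation}

\begin{lemma}\label{lem-onto}
Let $\Psi\in\cH_N$ have finite energy, and let $\Phi=\Phi[\Psi]$. Then
\[
 \la\Phi,K\Phi\ra\le C\la\Psi,H\Psi\ra,\qquad
 \|\Psi-J\Phi\|^2+\la\Psi,\hat S\Psi\ra\lesssim\la\Psi,(H+N^{-4})\Psi\ra .
\]
\end{lemma}

\begin{proof}
Let $\|\Psi\|=1$ and $t_i=\min_{j\ne i}|X_i-X_j|$. On the support of $\Phi$, we
have $\sum_{i<j}v(X_i-X_j)\le C\sum_it_i^{-4}$. The trap energy of $\Phi$ is at
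most that of $\Psi$. So the first bound follows from \eqref{eq-Dyson},
\eqref{eq-Q} and \eqref{eq-PhiQ}.

Pairs at distance greater than $N^2$ contribute at most $\ell^3N^{-4}$ to $S$.
For fixed $i$, the points $X_j$ with $t_j\ge t_i$ are $t_i$-separated. Thus
$S\lesssim N^{-4}+\sum_it_i^{-3}\1(t_i\le N^2)$ on the support of $\Phi$, and
\eqref{eq-Dyson} gives $\la\Phi,S\Phi\ra\lesssim Q(\Psi)+N^{-4}$.

Let $\1_{sep}$ be the indicator that all $|X_i-X_j|>\ell$, so that
$1-\1_{sep}\le CS$. If in addition all $|r_i|\le L$, then $\chi_{\rm id}=1$.
Hence $\la\Psi,J\Phi\ra=\|\1_{sep}\Phi\|^2$ up to a negligible error, while
$\|J\Phi\|\le\|\1_{sep}\Phi\|$. Up to a negligible error, this gives
\[
 \|\Psi-J\Phi\|^2\le1-\|\1_{sep}\Phi\|^2\le Q(\Psi)+C\la\Phi,S\Phi\ra .
\]
Finally, $\|\hat S^{1/2}\Psi\|\le\|\Psi-J\Phi\|+C\|S^{1/2}\Phi\|$.
\end{proof}

\section{Collisions in the Bose Gas}\label{sec-bose}

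Throughout this section, $N^{-1}\le\lambda\le\mu$, and $\Phi\in\Ran P_\lambda$ is
a unit vector. For $0\le s\le s_*:=1/\lambda$, the vector $\Phi_s=e^{sK}\Phi$ lies
in $\Ran P_\lambda$ and has norm at most $e$.

\subsection{Probabilities of clusters}

\begin{lemma}\label{lem-cluster}
Under the measure $|\Phi|^2d\uX$, the density of $X_1-X_2$ is at most
$C(\lambda/N)^{3/2}$, and the joint density of $(X_1-X_2,X_1-X_3)$ is
$\lesssim(\lambda/N)^3$. Moreover,
\begin{equation}\label{eq-SS}
 \la\Phi,S\Phi\ra\lesssim N^{1/2}\lambda^{3/2},\qquad
 \la\Phi,S'\Phi\ra\lesssim(d\lambda)^3,
\end{equation}
and there is an absolute constant $M$ with $\|\1(S\ge M-1)\Phi\|\le N^{-20}$.
\end{lemma}

\begin{proof}
As $v,U\ge0$, we have $|\Phi|\le\Theta:=e^{-s_*K_0}|\Phi_{s_*}|$ pointwise. Let
\[
 m(p)=1+N\lambda^{-1}|p|^2+N\lambda^{-2}|p|^4 .
\]
Then $\sum_im(p_i)\le N(1+s_*K_0+s_*^2K_0^2)$, where $p_i=-i\nabla_{X_i}$. Since
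$\Theta$ is symmetric, it follows that
$\la\Theta,m(p_1)\cdots m(p_k)\Theta\ra\le C_k$ for each $k$.

Consider a fixed number of disjoint groups of particles, of sizes $k_1,k_2,\dots$.
Apply the Cauchy-Schwarz inequality in Fourier space, at fixed total momentum of
each group. This bounds the joint density of the relative positions inside the
groups by $C\prod_j\|(1/m)^{*k_j}\|_\infty$. By scaling,
\[
 \|1/m\|_2^2\le C(\lambda/N)^{3/2},\qquad\|1/m\|_{3/2}^3\lesssim(\lambda/N)^3,
 \qquad\|1/m\|_1\le C\lambda^{3/2}/N .
\]
Young's inequality now gives the two density bounds. They imply \eqref{eq-SS},
since distances greater than $N^2$ contribute less than the right sides.

For the last claim, let $\omega'_{ij}=\omega_{ij}\1(|X_i-X_j|\le N^2)$. Let
$\Sigma_k$ be the sum of $\prod\omega'_{ij}$ over all forests on $\{1,\dots,N\}$
with $k$ edges. In $\la\Phi,\Sigma_k\Phi\ra$, a component with one edge gives a
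factor $\lesssim N^{1/2}\lambda^{3/2}\le N^{-1/2}$. A component with $j\ge2$
edges gives a factor $\lesssim N^{j+1}\|1/m\|_1^j\lesssim N^{-j/2}$. Thus
$\la\Phi,\Sigma_k\Phi\ra\lesssim N^{-k/2}$.

A forest with fewer than $k$ edges can be extended by any edge except for at most
$2k^2$ of them. Since $\omega'_{ij}\le1$ and $\sum\omega'_{ij}\ge S-1$, we get
$k!\,\Sigma_k\ge(S-1-2k^2)_+^k$. We choose $k=81$ and $M=2k^2+3$.
\end{proof}

\subsection{Regularity in a pair of variables}
We regard $\Phi$ as an even function of $R=X_1-X_2$ with values in
$\frh=L^2(dY\,dX_3\cdots dX_N)$, and set $\varphi=\Phi/f(R)$.

\begin{lemma}\label{lem-holder}
We have $N\|\varphi(R)-\varphi(0)\|_\frh\le C\lambda|R|^{1/2}$.
\end{lemma}

\begin{proof}
We first repeat the second moment estimate of \cite{ESY1}, including the trap.
It suffices to prove it for symmetric test functions. Write $K=\sum_jk_j$ with
$k_j=-\Delta_j+U_N(X_j)+\frac12\sum_{i\ne j}v(X_i-X_j)$. By symmetry,
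$\|K\Phi\|^2\ge N(N-1){\rm Re}\la k_1\Phi,k_2\Phi\ra$. Let
$k_j^0=-\Delta_j+\frac12v(R)$ for $j=1,2$. The function $k_1-k_1^0$ is
nonnegative and commutes with $k_2^0$, and vice versa. So we may replace $k_j$ by
$k_j^0$ for a lower bound. Since
$k_j^0\Phi=-f^{-1}\nabla_j\cdot f^2\nabla_j\varphi$, integration by parts gives
\[
 \la k_1^0\Phi,k_2^0\Phi\ra=\int f^2|\nabla_1\nabla_2\varphi|^2
 +2\int f^2\,\nabla_1\bar\varphi\cdot(\nabla^2\log f)\nabla_2\varphi .
\]
By \eqref{eq-soft} and Hardy's inequality, the last term is at most
$\frac18\|\nabla_1\nabla_2\varphi\|^2$ in modulus. Hence
$N\|\nabla_1\nabla_2\varphi\|\le C\|K\Phi\|$, which is at most $C\lambda$ for our
$\Phi$. The lemma follows from the Cauchy-Schwarz inequality in Fourier space,
because
\[
 \sup_{P\in\R^3}\int\frac{|e^{ip\cdot R}-1|^2}{|P/2+p|^2\,|P/2-p|^2}\,dp\le C|R|.
 \qedhere
\]
\end{proof}

Next, let $g:\R^3\to\frh$ be even and polynomially bounded, and put
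\[
 g_s^\sharp(R)=\sup_{|R'|\le|R|+2\sqrt s+C}
 \int s^{-3/2}e^{-c|R'-R''|^2/s}\,\|g(R'')\|_\frh\,dR'' .
\]

\begin{lemma}\label{lem-heat}
For suitable $C,c$ in this definition, and $0<s\le N$,
\[
 \|\nabla_R(f^{-1}e^{-sh}g)(R)\|_\frh
 \lesssim\min\{s^{-1/2},\la R\ra s^{-1}\}\,g_s^\sharp(R).
\]
\end{lemma}

\begin{proof}
By duality, we may take $g$ scalar. Let $u=e^{-sh}g$. The kernel of $e^{-sh}$ is
bounded by the free heat kernel. Consequently, $s$ times its time derivative also
has a Gaussian bound \cite[Chapter 6]{Ou}. Therefore
$|u|+s|hu|\le Cg_s^\sharp(R)$ on the ball of radius $|R|+2\sqrt s+C$, which
contains the support of $v$.

The function $u_1=u+\Gamma*(vu)$ is even and satisfies $-2\Delta u_1=hu$. So
$|u_1|+s|\Delta u_1|\le Cg_s^\sharp(R)$ on the same ball. The interior gradient
estimate gives $|\nabla u_1|\le Cs^{-1/2}g_s^\sharp(R)$ on $B(0,|R|+C)$. The
interior log-Lipschitz estimate and $\nabla u_1(0)=0$ give
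\[
 |\nabla u_1(R')|\le C\frac{|R'|}s\log\frac{2\sqrt s}{|R'|}\;g_s^\sharp(R)
 \qquad\text{for }|R'|\le\sqrt s .
\]
Hence $A:=\sup_{B(0,|R|+C)}|\nabla u_1|$ obeys the asserted bound.

The function $z=u-u_1(0)f$ solves $z+\Gamma*(vz)=u_1-u_1(0)$. By \eqref{eq-soft},
$|z|\le CA$ on the support of $v$. It follows that $|\nabla z(R)|\le CA$ and
$|z(R)|\le C\la R\ra A$. Since $\nabla(u/f)=\nabla(z/f)$ and
$|\nabla f|\le C\la R\ra^{-2}$, the proof is complete.
\end{proof}

Let $\1_{near}$ be the indicator of the event that $|R|\le d/2$ and
$|X_k-Y|\le d$ for some $k\ge3$. Let $\1_{far}=1-\1_{near}$.

\begin{prop}\label{prop-grad}
For $|R|\le N^2$,
\begin{align}
 N\|\nabla_R\varphi(R)\|_\frh&\lesssim\lambda^{7/4}\la R\ra+\lambda^{3/2},
 \label{eq-g1}\\
 N\|\1_{far}\nabla_R\varphi(R)\|_\frh
 &\lesssim(\lambda^{7/4}+\lambda^{3/2}d^{-1})\la R\ra .\label{eq-g2}
\end{align}
\end{prop}

\begin{proof}
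Write $K=h+\cE+\cI+\frac12U_N(R)$, where
$\cI=\sum_{k\ge3}(v(X_1-X_k)+v(X_2-X_k))$. The operator $\cE$ acts on $\frh$, is a
Schr\"odinger operator with nonnegative potential, and satisfies
$\cE\ge-\sum_{k\ge3}\Delta_k$. Duhamel's formula reads
\[
 \Phi=e^{-s_*h}e^{-s_*\cE}\Phi_{s_*}
 -\int_0^{s_*}e^{-sh}e^{-s\cE}\big(\tfrac12U_N(R)+\cI\big)\Phi_s\,ds .
\]
We apply $N\nabla_Rf^{-1}$ and use Lemma \ref{lem-heat} for each term.

Since $e^{-sh}f=f$, we may subtract $f(R)\Phi_{s_*}(0)/f(0)$ from $\Phi_{s_*}$ in
the first term. By Lemma \ref{lem-holder}, this term contributes
\[
 \lesssim\min\{\lambda^{1/2},\lambda\la R\ra\}\,
 \lambda\,(\la R\ra+\lambda^{-1/2})^{1/2}\le C\lambda^{7/4}\la R\ra .
\]

By Lemma \ref{lem-cluster}, $N\|U_N(R)\Phi_s(R)\|_\frh\le CN^{-17/4}|R|^2$. So the
trap contributes
$\lesssim N^{-17/4}(\la R\ra^2s_*^{1/2}+\la R\ra s_*)\le CN^{-7/4}\la R\ra$.

For fixed $R$, Hardy's inequality in the variables $X_k$ gives $\cI\le C\cE$. Also
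$\cI\le CN$, and Lemma \ref{lem-cluster} gives
$N\|\cI^{1/2}\Phi_s(R)\|_\frh\lesssim\lambda^{3/2}$. Thus
$g=Ne^{-s\cE}\cI\Phi_s$ satisfies
\[
 \sup_R\|g(R)\|_\frh\lesssim\min\{s^{-1/2},N^{1/2}\}\,\lambda^{3/2}.
\]
We multiply by $s^{-1/2}$ and integrate in $s$. This proves \eqref{eq-g1}.

For $|R|>d/2$, \eqref{eq-g2} follows from \eqref{eq-g1}. Let $|R|\le d/2$. Then
$\1_{far}$ is the projection $\1_*$ in $\frh$ onto the set where all
$|X_k-Y|>d$. The times $s\ge(d/L)^2$ contribute
$\lesssim\lambda^{3/2}\la R\ra\int_{(d/L)^2}^\infty s^{-3/2}ds
\lesssim\lambda^{3/2}\la R\ra/d$.
Let $s\le(d/L)^2$ and $|R''|\le d$. The supports of $\cI(R'')$ and $\1_*$ are at
distance at least $cd$. We use the Davies-Gaffney bound
$\|\1_Ae^{-s\cE}\1_B\|\le e^{-{\rm dist}(A,B)^2/4s}$, which holds in any
dimension. It shows that $\1_*g(R'')$ is negligible. Hence so is
$(\1_*g)^\sharp_s(R)$, and \eqref{eq-g2} follows.
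\end{proof}

\section{Equivalence with Point Bosons}\label{sec-comp}

In this section, we prove Theorem \ref{thm-main}.

\subsection{The dressed embedding}
The following description of a collision of two atoms is proved in Appendix
\ref{app-two}.

\begin{prop}\label{prop-two}
Assume \eqref{A1}. There is a unique solution of $h_4F=0$ with the symmetry of
$\cH_2$ which satisfies \eqref{eq-Fclass}, and \eqref{eq-a} holds for some real
$a$. Let $f$ be smooth, radial, and equal to $1-a/|R|$ for large $|R|$. Then
$F=2^{-1/2}(1-\tau)G$, where $G\in H^2_{loc}(\R^9)$ is invariant under the
exchange of the two atoms. The functions $w=G-f\,\alpha\otimes\alpha$ and
$\sigma=h_4G$ satisfy $\tau\sigma=\sigma$ and, for some $\kappa>0$ and a.e.\ $R$,
\begin{gather*}
 \|e^{\kappa|\br|}w(R,\cdot)\|_{H^1(d\br)}\le C\la R\ra^{-3},\qquad
 \|e^{\kappa|\br|}\nabla_Rw(R,\cdot)\|_{L^2(d\br)}\le C\la R\ra^{-4},\\
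 \|e^{\kappa|\xi|}\sigma(R,\cdot)\|_{L^2(d\br)}\le C .
\end{gather*}
\end{prop}

We take $f$ from \eqref{eq-v} and put $\eta=w/f$, which obeys the same bounds as
$w$. For a set $\cP$ of disjoint pairs of indices, define
\[
 T_\cP=\prod_{\{i,j\}\in\cP}\eta(X_i-X_j,r_i,r_j)
 \prod_{i\text{ not covered by }\cP}\alpha(r_i),\qquad T=\sum_\cP T_\cP .
\]
This is an ansatz of cluster type; correlated dipoles of this kind also appear in
the trial states of \cite{LT}. Let $T^{ij}$ be the same sum with the atoms $i,j$
left out. By the triangle inequality,
\begin{equation}\label{eq-T}
 \|T-\alpha^{\otimes N}\|_{L^2(d\ur)}\le e^{CS}-1,\qquad
 \|T^{ij}\|_{L^2(d\ur)}\le e^{CS}.
\end{equation}
Likewise, $e^{\kappa|r_i|}T$ and $e^{\kappa|r_i|}\nabla_{r_i}T$ have norm at most
$Ce^{CS}$, for small $\kappa$.

Let $\chi=\chi_0(S)$, where $0\le\chi_0\le1$ is smooth, equal to one on $[0,M-1]$
and zero on $[M,\infty)$. Let $\zeta=\prod_i\zeta_0(|r_i|/L)$, where
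$0\le\zeta_0\le1$ is smooth, equal to one on $[0,\frac12]$ and zero on
$[1,\infty)$. We define
\[
 \cJ\Phi=\cA(\zeta\,T\,\chi\,\Phi)\in\cH_N,\qquad\cR=H\cJ-\cJ K .
\]
Let $\cG$ be the set where $S(\uX)\le2M$ and all $|r_i|\le L$. For
$\Psi\in\cH_N$, put
$\Psi_*(\uX)=\sqrt{N!}\,\|\1_\cG\Psi(\uX,\cdot)\|_{L^2(d\ur)}$.

\begin{lemma}\label{lem-J}
We have $\|\cA\1_\cG\|\le C$. For $Z\in\{1,S,S'\}$, with $\hat1=1$,
\begin{equation}\label{eq-transfer}
 \|Z^{1/2}\Psi_*\|\le C\|\hat Z^{1/2}\Psi\|,\qquad
 \|\hat Z^{1/2}\cJ\Phi\|\le C\|Z^{1/2}\Phi\| .
\end{equation}
Moreover,
\begin{equation}\label{eq-iso}
 \|P_\mu(\cJ^*\cJ-1)P_\mu\|\lesssim N^{-1/2},\qquad
 \|(\cJ-J)P_\mu\|\lesssim N^{-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that a configuration and its image under $\pi$ both lie in $\cG$. Then
$|X_i-X_{\pi(i)}|\le3L$ for all $i$. Since $S\le2M$, at most $CM$ centers have a
neighbor within $3L$. Hence the $N!$ sets $\pi\cG$ have bounded overlap, which
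gives $\|\cA\1_\cG\|\le C$ and $\|\Psi_*\|\le C\|\Psi\|$. The weight $\hat Z$
commutes with $\cA$ and is comparable to $Z(\uX)$ on $\cG$. With \eqref{eq-T},
this proves \eqref{eq-transfer}.

Let $\Phi,\Phi'$ be unit vectors, $\Xi=\zeta T\chi\Phi$ and
$\Xi'=\zeta T\chi\Phi'$. Then
$\la\cJ\Phi,\cJ\Phi'\ra=\sum_\pi{\rm sgn}(\pi)\la\Xi,\pi\Xi'\ra$. The terms with
$\pi\ne{\rm id}$ only involve configurations with $S\ge c$. By the bounded
overlap, their sum is at most $C\|S^{1/2}\Phi\|\|S^{1/2}\Phi'\|$. For the
remaining term, \eqref{eq-T} gives $|\chi^2\|\zeta T\|_{L^2(d\ur)}^2-1|\le CS$, up
to a negligible error. Similarly, $\|(\cJ-J)\Phi\|\le C\|S^{1/2}\Phi\|$ up to a
negligible error; on $\{S>M\}$ one uses that $J$ is a contraction. Now
\eqref{eq-iso} follows from \eqref{eq-SS}.
\end{proof}

\subsection{The remainder}

\begin{prop}\label{prop-R}
The map $\cJ$ sends the domain of $K$ into that of $H$. Let
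$N^{-1}\le\lambda\le\mu$, and let $\Phi\in\Ran P_\lambda$ be a unit vector. Then,
for all $\Psi\in\cH_N$,
\begin{equation}\label{eq-R}
 |\la\Psi,\cR\Phi\ra|\lesssim N^{-3}\|\Psi\|
 +(\lambda^{7/4}+\lambda^{3/2}d^{-1})\|\hat S^{1/2}\Psi\|
 +\lambda^{3/2}\|(\hat S')^{1/2}\Psi\| .
\end{equation}
\end{prop}

\begin{proof}
{\em An identity.} Let $\tilde\Phi=\chi\Phi$ and
$\tilde\varphi_{ij}=\tilde\Phi/f(X_i-X_j)$. For two atoms, $hf=0$ and
$G/f=\alpha\otimes\alpha+\eta$ give
\begin{equation}\label{eq-two}
 h_4(G\tilde\varphi)-(G/f)\,h(f\tilde\varphi)
 =\sigma\tilde\varphi-4f\,\nabla_R\eta\cdot\nabla_R\tilde\varphi .
\end{equation}
Expand $H(T_\cP\tilde\Phi)-T_\cP K\tilde\Phi$, using $h_{at}\alpha=0$. For each
$\{i,j\}$, collect the terms which are internal to the block $\{i,j\}\in\cP$, and
the interaction of $i$ with $j$ when neither is covered by $\cP$. These add up to
\eqref{eq-two} times $T^{ij}$. Therefore
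\begin{align}
 H(T\tilde\Phi)-TK\tilde\Phi
 &=\sum_{i<j}\big(\sigma_{ij}\tilde\varphi_{ij}
 -4f\,\nabla_R\eta_{ij}\cdot\nabla_R\tilde\varphi_{ij}\big)T^{ij}\label{eq-r2}\\
 &\quad+\tilde\Phi\sum_\cP{\sum_{\{k,l\}}}'(I_{kl}-v_{kl})T_\cP\label{eq-r3}\\
 &\quad+m_1m_2\sum_iU_N(r_i)\,T\tilde\Phi .\label{eq-r1}
\end{align}
The primed sum runs over the pairs $\{k,l\}\notin\cP$ with at least one index
covered by $\cP$. To obtain $\cR\Phi$, we apply $\cA\zeta$ and add
$\cA[H,\zeta]T\tilde\Phi+\cA\zeta T[K,\chi]\Phi$. This computation is valid for
test functions $\Phi$. For fixed $N$, the result is a bounded operator from $H^1$
to $L^2$. So it extends to the domain of $K$, which proves the first claim.

{\em Small terms.} The term with $[H,\zeta]$ is negligible, and \eqref{eq-r1}
contributes at most $CN^{-3}$ in norm. The first and second partial derivatives of
$\chi$ are bounded and supported in $\{S\ge M-1\}$. If $\chi'$ is a first
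derivative, then
\[
 \|\nabla(\chi'\Phi)\|^2\le{\rm Re}\la(\chi')^2\Phi,K\Phi\ra
 +\||\nabla\chi'|\Phi\|^2 .
\]
By Lemma \ref{lem-cluster}, it follows that $\|[K,\chi]\Phi\|\le CN^{-9}$.

For the other terms, we use that every $\Xi$ supported in $\cG$ satisfies
\begin{equation}\label{eq-pair}
 |\la\Psi,\cA\Xi\ra|\le\int\Psi_*(\uX)\,\|\Xi(\uX,\cdot)\|_{L^2(d\ur)}\,d\uX .
\end{equation}

{\em Three or more atoms.} By \eqref{eq-I} and Proposition \ref{prop-two}, the
$L^2(d\ur)$ norm of \eqref{eq-r3} is at most
$C|\tilde\Phi|\sum\omega_{jk}\omega_{kl}$, summed over distinct $j,k,l$. If $l$ is
covered as well, the sum over its partner gives a factor bounded by $CM$. On
$\{S\le M\}$, we have $\sum\omega_{jk}\omega_{kl}\le CS'$. Thus the contribution
to \eqref{eq-pair} is at most
\[
 C\|(S')^{1/2}\Psi_*\|\,\|(S')^{1/2}\Phi\| .
\]
This loses a power of $d$, so we keep the original weight on the second factor.
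By the three-point density bound in Lemma \ref{lem-cluster},
$\la\tilde\Phi,\sum\omega_{jk}\omega_{kl}\,\tilde\Phi\ra\lesssim\lambda^3$. The
Cauchy-Schwarz inequality and \eqref{eq-transfer} then bound the contribution by
$\lesssim\lambda^{3/2}\|(\hat S')^{1/2}\Psi\|$.

{\em Two atoms.} With negligible error, we restrict $\sigma_{ij}$ to the set where
the four particles have diameter at most $L/2$. This set is invariant under
$\tau$, and on it the factors of $\zeta$ for $r_i,r_j$ equal one. Let
$\bar\varphi_{ij}$ be the mean of $\tilde\varphi_{ij}$ over $|R|\le L$, with $Y$
and the other centers fixed. The restricted function
$\zeta\sigma_{ij}\bar\varphi_{ij}T^{ij}$ is even under $y_i\leftrightarrow y_j$, so
$\cA$ annihilates it. We subtract it. The result is still supported in $\cG$.
After this change, the $L^2(d\ur)$ norm of \eqref{eq-r2} is at most
$C\sum_{i<j}\omega_{ij}g_{ij}$, where
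\[
 g_{ij}=\la R\ra^{-1}|\nabla_R\tilde\varphi_{ij}|
 +\1(|R|\le L)\,|\tilde\varphi_{ij}-\bar\varphi_{ij}|,\qquad R=X_i-X_j .
\]
We claim that
\begin{equation}\label{eq-g}
 N\|\omega_{12}^{1/2}g_{12}\|\lesssim\lambda^{3/2},\qquad
 N\|\1_{far}\,\omega_{12}^{1/2}g_{12}\|\lesssim\lambda^{7/4}+\lambda^{3/2}d^{-1}.
\end{equation}
On the ball $|R|\le L$, the function $\1_{far}$ does not depend on $R$. So
Poincar\'e's inequality reduces the second part of $g_{12}$ to the first. The term
containing $\nabla\chi$ is $O(N^{-19})$. The region $|R|>N^2$ contributes
$\lesssim N^{-4}$, since $\|\nabla_R\varphi\|\le C$. For the rest, we use
Proposition \ref{prop-grad} and $\int_{|R|\le N^2}\omega_{12}\,dR\lesssim1$. This
proves \eqref{eq-g}.

Finally, split each $g_{ij}$ with the indicators $\1_{far}$ and $\1_{near}$ of the
pair $\{i,j\}$. We have $\sum_{i<j}\omega_{ij}\1_{near}\le CS'$. Insert this in
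\eqref{eq-pair}, and use the Cauchy-Schwarz inequality, \eqref{eq-transfer} and
\eqref{eq-g}. This gives the last two terms of \eqref{eq-R}.
\end{proof}

Since $\hat S'\le2\hat S\le2$, Proposition \ref{prop-R} and Lemma \ref{lem-onto}
imply
\begin{equation}\label{eq-R0}
 \|\cR P_\lambda\|+\|(H+N^{-1})^{-1/2}\cR P_\lambda\|\lesssim\lambda^{3/2}
 \qquad\text{for }N^{-1}\le\lambda\le\mu .
\end{equation}
Between states of energy $O(N^{-1})$, this bounds $\cR$ by $N^{-2}$, up to
logarithms. That is the size of a single excitation energy, so we must gain a
power of $N$.

\subsection{Proof of Theorem \ref{thm-main}}
Let $\lambda=\Lambda/N$. Constants may now depend on $\Lambda$.

{\em Step 1: a first approximation.} Let $\Psi\in\Ran\Pi_\lambda$, and put
$\Phi=P_\mu\Phi[\Psi]$. By Lemma \ref{lem-onto},
$\|(1-P_\mu)\Phi[\Psi]\|\le C(\lambda/\mu)^{1/2}\|\Psi\|$. With \eqref{eq-iso}, we
obtain
\begin{equation}\label{eq-step1}
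 \Phi\in\Ran P_\mu,\qquad\|\Phi\|\le\|\Psi\|,\qquad
 \|\Psi-\cJ\Phi\|\lesssim N^{-1/6}\|\Psi\| .
\end{equation}

{\em Step 2: three-atom collisions are rare.} Let $\Psi\in\Ran\Pi_\lambda$ be a
unit vector. Step 1, applied to $(H+\lambda)\Psi$, gives
$(H+\lambda)\Psi=\cJ\Phi_1+\Xi$, where $\Phi_1\in\Ran P_\mu$,
$\|\Phi_1\|\le2\lambda$ and $\|\Xi\|\lesssim N^{-7/6}$. Let
$\Phi_2=(K+\lambda)^{-1}\Phi_1$, so that $\|\Phi_2\|\le2$. Then
\[
 (H+\lambda)(\Psi-\cJ\Phi_2)=\Xi-\cR\Phi_2 .
\]
By Lemma \ref{lem-onto} and \eqref{eq-R0},
\[
 \|\hat S^{1/2}(\Psi-\cJ\Phi_2)\|\lesssim\|(H+\lambda)^{-1/2}(\Xi-\cR\Phi_2)\|
 \lesssim N^{-2/3}+\mu^{3/2}.
\]
By \eqref{eq-transfer} and \eqref{eq-SS},
$\|(\hat S')^{1/2}\cJ\Phi_2\|\lesssim(d\mu)^{3/2}=N^{-3/4}$. We conclude that
$\|(\hat S')^{1/2}\Pi_\lambda\|\lesssim N^{-2/3}$.

{\em Step 3: the main estimate.} We insert this bound and
$\|\hat S^{1/2}\Pi_\lambda\|\lesssim N^{-1/2}$ into \eqref{eq-R}. Since $\Lambda$
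is arbitrary, we may double it, and find
\begin{equation}\label{eq-key}
 \|\Pi_{2\lambda}\cR P_{2\lambda}\|\le\epsilon,\qquad
 \epsilon:=C(\log N)^CN^{-13/6}.
\end{equation}

{\em Step 4: localization in energy.} Let $A,B$ be self-adjoint, with $B$ bounded,
$B\le E$ and $A\ge E+\delta$. Then
\begin{equation}\label{eq-syl}
 \|Z\|\le\delta^{-1}\|AZ-ZB\|,
\end{equation}
because $Z=\int_0^\infty e^{-sA}(AZ-ZB)e^{sB}ds$. Together with \eqref{eq-R0}, this
gives
\begin{equation}\label{eq-loc}
 \|(1-\Pi_{2\lambda})\cJ P_\lambda\|\lesssim N^{-1/2},\qquad
 \|\Pi_\lambda\cJ(P_\mu-P_{2\lambda})\|\lesssim N^{-1/2}.
\end{equation}

{\em Proof of (a).} The lower bound on $\|J\Phi\|$ follows from \eqref{eq-iso}. For
$\Phi\in\Ran P_\lambda$,
\[
 \frac d{ds}\,e^{isH}\Pi_{2\lambda}\cJ e^{-isK}\Phi
 =ie^{isH}\Pi_{2\lambda}\cR e^{-isK}\Phi .
\]
We integrate up to $s=N^2t$ and use \eqref{eq-key}. Then we remove $\Pi_{2\lambda}$
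by \eqref{eq-loc}, and replace $\cJ$ by $J$ using \eqref{eq-iso}.

{\em Proof of (b).} Take $\Phi$ from \eqref{eq-step1}, and let
$\Phi'=(P_\mu-P_{2\lambda})\Phi$. By \eqref{eq-iso}, \eqref{eq-step1} and
\eqref{eq-loc},
\[
 \|\Phi'\|^2=\la\Phi,\Phi'\ra\lesssim|\la\Psi,\cJ\Phi'\ra|+N^{-1/6}\|\Phi'\|
 \lesssim N^{-1/6}\|\Phi'\| .
\]
So $P_{2\lambda}\Phi$ has the required properties. By \eqref{eq-iso}, it differs
from $P_{2\lambda}\cJ^*\Psi$ by $o(1)$. We record that, uniformly over unit vectors
$\Psi\in\Ran\Pi_\lambda$,
\begin{equation}\label{eq-adj}
 \|\Psi-JP_{2\lambda}\cJ^*\Psi\|\to0,\qquad\|P_{2\lambda}\cJ^*\Psi\|\to1 .
\end{equation}

{\em Proof of (c).} Let $E\le\lambda$. By \eqref{eq-key} and \eqref{eq-syl},
\[
 \|(\Pi_{2\lambda}-\Pi_{E+2\epsilon})\cJ P_E\|\le\tfrac12,\qquad
 \|(P_{2\lambda}-P_{E+2\epsilon})\cJ^*\Pi_E\|\le\tfrac12 .
\]
The first bound, \eqref{eq-iso} and \eqref{eq-loc} show that
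$\Pi_{E+2\epsilon}\cJ$ is injective on $\Ran P_E$. The second bound and
\eqref{eq-adj} show that $P_{E+2\epsilon}\cJ^*$ is injective on $\Ran\Pi_E$.
Comparing dimensions, we get $|E_j(H)-E_j(K)|\le2\epsilon$ whenever one of these
eigenvalues is at most $\lambda$. Multiplication by $N^2$ gives (c).
\qed

\section{Condensation, Excitation Spectrum and GP Dynamics}\label{sec-GP}

We first show that closeness of the wave functions implies closeness of the
marginals. This needs an argument, because $\cB_k$ contains the factor
$\sqrt{N!/(N-k)!}$.

\begin{lemma}\label{lem-marg}
Let $\Psi_N,\Phi_N$ be unit vectors with $\|\Psi_N-J\Phi_N\|\to0$. Then
$\tr|\gamma^{(k)}_{\Psi_N}-\gamma^{(k)}_{\Phi_N}|\to0$ for every $k$.
\end{lemma}

\begin{proof}
We claim that $\|\cB_1\|\le C$ on $\cH_n$, uniformly in $n$. Let $c_1,c_2$ be the
annihilation fields of the two species. Up to a sign,
\[
 \sqrt n\,(\cB_1\Psi)(X)=\int\alpha(r)\,c_1(X+m_2r)\,c_2(X-m_1r)\Psi\,dr .
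\]
Write $\alpha=\sum_{z\in{\mathbb Z}^3}\alpha_z$, using a smooth partition of unity
at unit scale. Then $\sum_z\|\hat\alpha_z\|_1\le C\sum_z\|\alpha_z\|_{H^2}<\infty$.
Fix $z$, and let $X$ range over a unit cube. We may restrict the fields $c_1,c_2$ to
cubes $\Omega_1,\Omega_2$ of bounded size, and then let $X$ range over $\R^3$. Up to
a constant, the Fourier transform in $X$ is
\[
 \int\hat\alpha_z(p)\,\hat c_1(m_1P-p)\,\hat c_2(m_2P+p)\Psi\,dp .
\]
The restricted field satisfies $\|\hat c_2(p)\|\le C$, by the anticommutation
relations. So the squared $L^2(dP)$ norm is at most
$C\|\hat\alpha_z\|_1^2\int_{\Omega_1}\|c_1(x)\Psi\|^2dx$. The sum over the unit
cubes is at most $Cn\|\hat\alpha_z\|_1^2\|\Psi\|^2$. We take square roots and sum
over $z$, which proves the claim. By iteration, $\|\cB_k\|\le C^k$.

We may therefore replace $\Psi_N$ by $J\Phi_N$. In $\cB_kJ\Phi_N$, the permutations
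which move one of the indices $i\le k$ are supported where $|r_i|\ge\ell/2$. Their
total contribution is negligible. The others give the $k$-th marginal of
$\1_{sep}\Phi_N$, times $1+o(1)$. Since $\|\1_{sep}\Phi_N\|\ge\|J\Phi_N\|\to1$, the
lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm-static}}
The statements on eigenvalues follow from Theorem \ref{thm-main}(c), (B2) and (B3).
Let $\Psi$ be a normalized ground state of $H$, with eigenvalue $E$, and take
$\Lambda>e_{GP}+1$. By \eqref{eq-key} and \eqref{eq-syl},
\[
 \|(P_{2\lambda}-P_{E+N^{-2}})\cJ^*\Psi\|\le N^2\epsilon\to0 .
\]
By \eqref{eq-adj}, there are unit vectors $\Phi\in\Ran P_{E+N^{-2}}$ with
$\|\Psi-J\Phi\|\to0$. In the original units, their energy is $Ne_{GP}+o(N)$. Now we
apply (B2) and Lemma \ref{lem-marg}.
\qed

\subsection{Proof of Theorem \ref{thm-dyn}}
Let $\Phi_N$ be the normalization of $\Phi[\Psi_N]$. By \eqref{eq-PhiQ} and Lemma
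\ref{lem-onto}, $\la\Phi_N,K\Phi_N\ra\le C/N$ and $\|\Psi_N-J\Phi_N\|\to0$. We
apply Theorem \ref{thm-main}(a) to $P_{\Lambda/N}\Phi_N$, and use that $J$ is a
contraction. This gives
\[
 \limsup_{N\to\infty}\|\Psi_N(t)-J\Phi_N(t)\|\le C\Lambda^{-1/2},
\]
with $C$ independent of $\Lambda$. So the left side is zero. The convergence
statements follow from Lemma \ref{lem-marg}, at times $0$ and $t$, and from (B1).

It remains to construct initial data. Given $\phi_0\in H^1$, let $\Phi_0$ be
$\phi_0^{\otimes N}$ in the units of Section \ref{sec-not}. Then
$\la\Phi_0,K\Phi_0\ra\le C/N$, so $\Phi=P_\mu\Phi_0$ satisfies
$\|\Phi-\Phi_0\|\to0$. By \eqref{eq-iso}, \eqref{eq-R}, \eqref{eq-transfer} and
\eqref{eq-SS},
\[
 |\la\cJ\Phi,H\cJ\Phi\ra-\la\Phi,K\Phi\ra|
 \lesssim N^{-1/2}\mu+N^{-1/4}\mu^{3/2}\le2N^{-7/6}.
\]
Thus the normalization of $\cJ\Phi$ obeys the energy bound. By \eqref{eq-iso} and
Lemma \ref{lem-marg}, its first marginal tends to $|\phi_0\ra\la\phi_0|$.
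\qed

\appendix

\section{Zero energy scattering of two atoms}\label{app-two}

We prove Proposition \ref{prop-two}. The operator $h_4$ acts on functions of $\xi$
with the symmetry of $\cH_2$, unless stated otherwise. For even functions
$\psi(R)$, let
\[
 j\psi=2^{-1/2}(1-\tau)(\psi\,\alpha\otimes\alpha),\qquad
 B\psi=2^{-1/2}(1-\tau)(I\psi\,\alpha\otimes\alpha).
\]
Then $h_4j=-2j\Delta+B$, and $j^*u=\sqrt2\int u\,\alpha\otimes\alpha\,d\br$. We
write $\tau\br=(x_1-y_2,x_2-y_1)$, and note that $|\xi|\le C(|\br|+|\tau\br|)$.

{\em Step 1: coercivity.} We claim that
\begin{equation}\label{eq-hardy}
 h_4\ge c\la\xi\ra^{-2},\qquad A:=h_4+jj^*\ge c .
\end{equation}
By translation invariance, it suffices to prove this with $\sH_2$ in place of
$h_4$. Let $\Psi\in\cH_2$ and $\Phi=\Phi[\Psi]$. Decomposing $\Psi$ with the
functions $\chi_\cM$ and the projections $q_e$, we find
\[
 \|\la\xi\ra^{-1}\Psi\|^2\le CQ(\Psi)+C\|\la R\ra^{-1}\Phi\|^2\le CQ(\Psi),
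\]
by Hardy's inequality and \eqref{eq-PhiQ}. The function
$(1-\chi_{\rm id})\,\alpha\otimes\alpha$ decays exponentially in $\xi$, so
$\|j^*\Psi-\Phi\|\le C\|\la\xi\ra^{-1}\Psi\|$. Hence
$\|\Psi\|^2\le2\|j^*\Psi\|^2+CQ(\Psi)$. Now \eqref{eq-Q} gives \eqref{eq-hardy}.

{\em Step 2: mapping properties.} Until Step 5, the size of a function at a point
means its $L^2$ norm on the unit ball about that point. Let $\cO_p$ be the class of
functions of size at most $C(1+\tau)(\la R\ra^{-p}e^{-\kappa|\br|})$, for some
$\kappa>0$. Let $O_p$ be the class of functions of $R$ of size at most
$C\la R\ra^{-p}$. The maps $j,j^*$ preserve the index $p$. By \eqref{eq-I}, the maps
$B,B^*$ raise it by three.

The operators $j^*j-1$ and $B^*j$ send polynomially bounded functions to
exponentially decaying ones. For the terms containing $\tau$, this follows from
$|\xi|\le C(|\br|+|\tau\br|)$. The remaining term of $B^*j$ is multiplication by
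$\int I\,\alpha(r_1)^2\alpha(r_2)^2d\br$. It decays exponentially by Newton's
theorem, because each atom is neutral and spherically symmetric.

We use the Combes-Thomas argument \cite{CoT}. Let $g$ be bounded, $1$-Lipschitz and
invariant under the exchanges of like particles. Then
$e^{\kappa g}Ae^{-\kappa g}=A+O(\kappa)$ as forms on $H^1$, uniformly in $g$. By
\eqref{eq-hardy}, $e^{\kappa g}A^{-1}e^{-\kappa g}$ is uniformly bounded for small
$|\kappa|$. So the matrix elements of $A^{-1}$ between unit balls decay
exponentially in their distance modulo the exchanges. It follows that $A$ is
invertible on polynomially bounded functions, and that $A^{-1}\cO_p\subset\cO_p$.

{\em Step 3: existence and uniqueness.} Since $B1\in\cO_3$, we have
$\la\xi\ra B1\in L^2$. By \eqref{eq-hardy}, the functions
$-(h_4+\delta)^{-1}B1$ are bounded in $\la\xi\ra L^2$ as $\delta\downarrow0$. Let $u$
be a weak limit, and let $F=j1+u$. Then $F$ is real and rotation invariant,
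$h_4F=0$, and \eqref{eq-Fclass} holds.

Let $u'$ be the difference of two such solutions, and let $z_s$ be an invariant
cutoff at $|\xi|\sim s$. Then
$\la z_su',h_4z_su'\ra\le C\int|\nabla z_s|^2|u'|^2\to0$ as $s\to\infty$. By
\eqref{eq-hardy}, $u'=0$.

{\em Step 4: asymptotics.} The radial function $\psi=j^*F$ satisfies
$2\Delta\psi=B^*F$ and $\psi-1\in\la R\ra L^2$. Moreover,
$B^*F=B^*j1+B^*u\in\la R\ra^{-2}L^2\subset L^1\cap L^2$. By the mean value property
of harmonic functions, $\psi=1-\Gamma*B^*F$. In particular, $\psi$ is bounded. From
$AF=j\psi$, we get $F\in\cO_0$, and then
\[
 A(F-j\psi)=jB^*F-B\psi+j(1-j^*j)\psi\in\cO_3 .
\]
Thus $F-j\psi\in\cO_3$, and therefore $B^*F\in O_6$. Newton's theorem now gives
\eqref{eq-a}, with $8\pi a=\int B^*F$.

Let $I_3=|R|^{-3}r_1\cdot r_2-3|R|^{-5}(r_1\cdot R)(r_2\cdot R)$ be the dipole term
of $I$, multiplied by a smooth radial cutoff which vanishes near $R=0$. The function
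$I_3\,\alpha\otimes\alpha$ is orthogonal to $\alpha\otimes\alpha$. Using the inverse
on the orthogonal complement, define
\[
 w_1=-\big(h_{at}(r_1)+h_{at}(r_2)\big)^{-1}I_3\,\alpha\otimes\alpha,\qquad
 G_1=f\,\alpha\otimes\alpha+w_1 .
\]
The function $w_1$ is a finite sum of products. In each product, one factor is a
smooth function of $R$, homogeneous of degree $-3$ at infinity, and the other is an
exponentially decaying $H^2$ function of $\br$. So $w_1$ obeys the bounds claimed
for $w$. We have
\[
 h_4G_1=(-2\Delta f+fI-I_3)\,\alpha\otimes\alpha+(-2\Delta_R+I)w_1 .
\]
Since $|I-I_3|\le C|\br|^3|R|^{-4}$ for large $|R|$ and $|\br|\le|R|/4$, it follows
as in \eqref{eq-I} that
\begin{equation}\label{eq-G1}
 \|e^{\kappa|\br|}h_4G_1(R,\cdot)\|_{L^2(d\br)}\le C\la R\ra^{-4}.
\end{equation}
Let $F_1=2^{-1/2}(1-\tau)G_1$. Then $j^*F_1-f$ decays exponentially, so
$A(F-F_1)=j(\psi-j^*F_1)-h_4F_1\in\cO_4$. Hence $F-F_1\in\cO_4$.

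Let $\theta$ be a smooth function of $\la\br\ra/\la\tau\br\ra$ with
$\theta+\tau\theta=1$, and with $\theta=1$ where this ratio is at most $\frac12$.
Put $G=\sqrt2\,\theta F$. Then $F=2^{-1/2}(1-\tau)G$, so $\sigma=h_4G$ satisfies
$\tau\sigma=\sigma$. Also $\sigma=\sqrt2[h_4,\theta]F$ is supported where
$\la\br\ra$, $\la\tau\br\ra$ and $\la\xi\ra$ are comparable, and $F$ decays
exponentially there. Finally,
\[
 G-G_1=\sqrt2\,\theta(F-F_1)-(1-\theta)G_1-\theta\,\tau G_1
\]
has size at most $C\la R\ra^{-4}e^{-\kappa|\br|}$.

{\em Step 5: bounds at fixed $R$.} Let $\Omega\subset\Omega'$ be concentric balls in
$\R^9$ of radii $1$ and $2$. For any $u\in H^2(\Omega')$, with or without symmetry,
\begin{equation}\label{eq-reg}
 \|\1_\Omega(|u|+|\nabla u|)\|_{L^\infty_RL^2_\br}
 \le C\|u\|_{L^2(\Omega')}+C\|\1_{\Omega'}h_4u\|_{L^\infty_RL^2_\br}.
\end{equation}
Indeed, Caccioppoli's inequality bounds $u$ and $\nabla u$ locally in
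$L^2_RL^2_\br$. By Hardy's inequality at fixed $R$, a local bound on $u$ and
$\nabla u$ in $L^p_RL^2_\br$ gives the same bound on the potential times $u$. The
gradient of the fundamental solution of the kinetic operator is $O(|\xi|^{-8})$. Its
integral over $\br$ is $O(|R|^{-2})$, which lies in $L^{4/3}_{loc}$. With cutoffs,
Young's inequality improves $p=2$ to $p=4$, and then to $p=\infty$.

We apply \eqref{eq-reg} to $F$, and obtain the bound on $\sigma$. Then we apply it
to $G-G_1$, using $h_4(G-G_1)=\sigma-h_4G_1$ and \eqref{eq-G1}. Since
$w=w_1+(G-G_1)$, this completes the proof.
\qed

\section{Verification of the hypotheses}

We prove Theorem \ref{thm-class}, with the constants of Proposition
\ref{prop-coer}. The assumption on $W$ gives $\sH_n\ge\sH_n^0+C_0\nu_{b_0}$. So
\eqref{eq-coer} holds with $\sH_n$ on the left side. By \eqref{eq-geom},
\[
 \nu_b\le2(n-|\cM|)+2\sum_{e\in\cM}\1(t_e\le2b)
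\]
on the support of $\chi_\cM$. By \eqref{eq-Dyson},
$\la\Psi,\nu_b\Psi\ra\le C_bQ(\Psi)$. This proves \eqref{A1}, the case $n=1$ being
trivial.

For \eqref{A2}, take $n=2$ in \eqref{eq-coer}. The forms in its second line are
nonnegative and do not act on $\br$. We keep only their components along
$\alpha\otimes\alpha$ for $|\cM|=2$, and remove the center of mass. This gives
\begin{equation}\label{eq-ref}
 \la u,h_4u\ra\ge2\int\big(|\nabla\Phi|^2-C_1|R|^{-4}|\Phi|^2\big)dR,
 \qquad\Phi=\Phi[u].
\end{equation}
Let $z(R)=z_0(|R|/s)$, where $z_0$ is smooth, equal to one on $[0,1]$ and zero on
$[2,\infty)$. With $\theta$, $G$ and $f$ as in Appendix \ref{app-two}, choose
\[
 u=2^{-1/2}(1-\tau)(zG)=\big(\theta z+\tau(\theta z)\big)F ,
\]
and let $s\to\infty$. Since $h_4F=0$, the IMS formula and Proposition
\ref{prop-two} give
\[
 \la u,h_4u\ra=2\int|\nabla z|^2f^2\,dR+o(1).
\]
For $|R|\ge s$, we have $\Phi=zf+O(|R|^{-3})$ and
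$\nabla\Phi=\nabla(zf)+O(|R|^{-4})$. As $f$ is harmonic there, this region
contributes
\[
 2\int_{|R|>s}|\nabla(zf)|^2+o(1)=2\int|\nabla z|^2f^2-8\pi a+o(1)
\]
to the right side of \eqref{eq-ref}. In the ball $|R|<s$, we use the proof of
\eqref{eq-Dyson} on each ray. Since $8C_1\le\rho^2$, this region contributes at
least $\int_{|R|<s}|\nabla\Phi|^2$. The function $\Phi$ vanishes for $|R|<\rho/2$
and equals $1+o(1)$ on $|R|=s$, so this integral is at least $2\pi\rho+o(1)$.
Altogether, $8\pi a\ge2\pi\rho>0$.
\qed

\end{document}
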